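# A short proof that non-uniquely ergodic interval exchanges have Hausdorff codimension 1/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chaika and Masur proved that, in the hyperelliptic Rauzy class on $d\ge4$ letters, the non-uniquely ergodic interval exchanges have Hausdorff dimension $d-\frac32$. We give a short proof. It combines a count of Rauzy cones with an upper bound on how much of a line they can cover. The same proof works for every irreducible permutation of genus at least two, which answers a question of Chaika and Masur.

## 1. Introduction

Let $\pi$ be an irreducible permutation on $d$ letters. Let $\mathrm{NUE}(\pi)$ be the set of length vectors in the standard $(d-1)$-simplex whose interval exchange is not uniquely ergodic.

**Theorem.** *If $\pi$ has genus at least two, then $\dim_H \mathrm{NUE}(\pi)=d-\frac32$. In particular, this holds throughout the hyperelliptic Rauzy class for every $d\ge4$.*

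**Previous results.** Masur and Smillie [MS] showed that the codimension is less than $1$. The upper bound
$$\dim_H\mathrm{NUE}(\pi)\le d-\tfrac32\qquad\text{for every irreducible }\pi$$
follows from Masur's theorem [Ma]; see [AC, Theorem 1.6 and §6]. Like Chaika and Masur, we quote this bound and prove the matching lower bound.

The lower bound is due to Athreya and Chaika [AC] for the class of $(4321)$, and to Chaika and Masur [CM] for all hyperelliptic classes. The other classes are left as an open question in [CM]. Recently Wei used effective equidistribution in homogeneous spaces to prove the corresponding statement for translation surfaces in $\mathcal H(1,1)$ [W2], and in one nonhyperelliptic component of each $\mathcal H(g-1,g-1)$, $g\geq3$ [W1].

**What is new.** Chaika and Masur show that many two-dimensional planes keep a large intersection with their set at every stage of its construction. This requires large deviation estimates, control of singular directions, the Avila–Viana twisting theorem and an iterated "illumination" argument. Our proof uses none of these, because it never bounds a slice from below.

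We build nested unions $E_n$ of Rauzy cones whose matrices have size about $Q_n$. The main estimates are the following, up to negligible factors.

1. By counting, $E_n$ has volume at least $1/Q_n$ in the unit ball.
2. Every segment of length $r$ in a certain fixed direction meets $E_n$ in length at most $\sqrt r/Q_n$.

By Fubini, a ball of radius $r$ then contains at most a fraction $r^{d-1/2}$ of $E_n$. Since the cones become thin, this gives a Frostman estimate on the limit set.

Sections 2–6 prove the Chaika–Masur theorem. Section 7 extends it to all permutations of genus at least two; to my knowledge this extension is new.

Alternating the winners between two groups of letters is an idea going back to Keane [K2], and our paths are modelled on those of [AC, CM]. The lines we use come from horocycles, as in [MW, AC]. No result of [CM] is used.

## 2. Standard facts

We write $|\cdot|$ for the $\ell^1$ norm, $\|\cdot\|$ for the associated operator norm, and $\mathbb R^d_+$ for the closed orthant. We work with the cone $\mathcal N(\pi)$ over $\mathrm{NUE}(\pi)$, so the goal is
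$$\dim_H\mathcal N(\pi)\ge d-\tfrac12 .$$
See [Vi] for the background in this section.

A permutation is written as two rows of letters. In an arrow of Rauzy induction, the last letter of one row (the *winner*) beats the last letter of the other row (the *loser*). The loser is moved, within its row, to the place just after the winner. A *round* is a loop in which one winner beats, once each, all letters that follow it in the other row.

The matrix $M$ of an arrow expresses the old lengths in terms of the new ones: it adds the loser's coordinate to the winner's. Equivalently, right multiplication by $M$ adds the winner's column to the loser's. The matrix of a path is the product of these matrices from left to right, and has determinant $1$. We use the same symbol for a path and its matrix.

The *cone* of a path $M$ is $M\mathbb R^d_+$. Its interior consists of the length vectors whose induction begins with $M$. A set of paths from one vertex is *prefix-free* if none is an initial segment of another. Their cones then have disjoint interiors.

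We use three classical facts.

**(F1)** Rauzy classes are strongly connected, and each vertex has a loop with positive matrix. For almost every length vector, the induction path contains every finite path of the class [V2, Ke].

**(F2)** If the lengths are rationally independent, the exchange is minimal and its induction path is infinite. It is then uniquely ergodic if and only if the cones of the initial segments of this path intersect in a single ray [K1, V1, Vi].

**(F3)** For $\tau\in\mathbb R^d$, let $h_i^+$ and $-h_i^-$ be the sums of $\tau_j$ over the letters before $i$ in the top and bottom rows respectively. Put $h=h^++h^-=:\Omega_\pi\tau$. The genus is $\frac12\operatorname{rank}\Omega_\pi$. Call $\tau$ a *suspension vector* if its sums over the nonempty proper initial segments of the top row are positive, and those of the bottom row are negative. Suspension vectors exist. If $M$ is a path from $\pi$ to $\pi'$, then $M^{-1}$ sends suspension vectors for $\pi$ to suspension vectors for $\pi'$, and $\Omega_{\pi'}M^{-1}\tau=M^Th$ [V2, Vi].

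A suspension vector has $h^\pm\ge0$ and $h>0$. Each letter has a successor in at least one row, so each $\tau_i$ is a difference of two entries of $h^+$ or of two entries of $h^-$. Hence $|\tau_i|\le |h|$. Applying this at the end of a path $M$ gives, for a fixed suspension vector $\tau$,
$$|M^{-1}\tau|=O(\|M\|).\tag{1}$$

Finally, induction passes to a first return map and preserves the number of ergodic measures. So $M\mathcal N(\pi')\subset\mathcal N(\pi)$, and $\dim_H\mathcal N$ is constant on each Rauzy class.

## 3. The construction

Until Section 7 we assume that
$$\pi=\begin{pmatrix}\sigma_0\ \ a\ \ b\\ b\ \ a\ \ \sigma_1\end{pmatrix},\qquad\text{where }\sigma=\begin{pmatrix}\sigma_0\\ \sigma_1\end{pmatrix}\text{ is irreducible on }m=d-2\ge2\text{ letters}.\tag{2}$$
The hyperelliptic permutation $\binom{1\ \cdots\ d}{d\ \cdots\ 1}$ has this form for every $d\geq4$.

Let $\alpha$ be the last letter of $\sigma_1$ and $\beta$ the last letter of $\sigma_0$. Let $\gamma$ be the letter following $\alpha$ in $\sigma_0$; possibly $\gamma=\beta$. We write
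$$\lambda=(x,\lambda_a,\lambda_b)\in\mathbb R^m\times\mathbb R^2,\qquad w=w(\lambda)=\lambda_a+\lambda_b .$$

### Many loops on $m$ letters

Fix a loop $P$ at $\sigma$ with positive matrix. By appending a round of $\alpha$, we may assume that its last arrow is "$\alpha$ beats $\gamma$". A positive matrix strictly contracts Hilbert's projective metric, and path matrices do not expand it [Bi]. Fix $c\in(0,\log2]$ such that $P$ contracts this metric by the factor $e^{-c}$.

Now fix $\eta\in(0,c/2)$. Implied constants may depend on $\eta$ and the other fixed data, but never on $n$ or on the choice of paths. Note that $c$ does not depend on $\eta$.

For a cone $Y\subset\mathbb R^m_+$, let $\mu(Y)$ be the proportion of $\{x\ge0:|x|\le1\}$ that it occupies. If a path matrix $G$ has all column sums in $[\rho/\kappa,\rho]$, then $\det G=1$ gives
$$\rho^{-m}\mu(Y)\le\mu(GY)\le\kappa^m\rho^{-m}\mu(Y).\tag{3}$$

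**Lemma 1.** *For each $n\ge1$ there are an integer $R_n$ with $2^{n^2}\le R_n\le e^{O(n^2)}$ and a finite prefix-free set $\mathcal A_n$ of loops at $\sigma$, all ending with $P$, such that:*

1. *$\#\mathcal A_n\ge e^{-\eta n^2-O(n)}R_n^m$;*
2. *every entry of every $A\in\mathcal A_n$ is $\asymp R_n$;*
3. *every $A\in\mathcal A_n$ is within $O(e^{-cn^2}R_n)$ of a matrix of rank one.*

*Proof.* Let $\kappa$ be the ratio of the largest entry of $P$ to the smallest. The column sums of any path ending with $P$ agree up to a factor $\kappa$.

Consider the paths from $\sigma$ that stop as soon as they have completed an occurrence of $P$. They form a prefix-free set of loops. By (F1), their cones cover almost all of $\mathbb R^m_+$. Choose a finite subset $\mathcal W$ whose cones leave uncovered a set $Y$ with $\kappa^m\mu(Y)\le1-e^{-\eta}$. By (3), if $G$ ends with $P$, then the cones of the paths $GW$, $W\in\mathcal W$, fill a proportion at least $e^{-\eta}$ of the cone of $G$.

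Put $j=n^2$. The loops $A=PW_1\cdots W_j$ with $W_i\in\mathcal W$ are prefix-free, and their cones have total measure $\gtrsim e^{-\eta j}$. Their norms lie between $2^j$ and $e^{O(j)}$. So there is a power of two $R_n$ such that the loops with $R_n\le\|A\|<2R_n$ have total measure $\gtrsim e^{-\eta j}/j$. Let $\mathcal A_n$ be this set.

By (3), each of its cones has measure $O(R_n^{-m})$, which gives the first claim. Since $A$ begins and ends with $P$, its entries agree up to a factor $\kappa^2$, which gives the second. Since $A$ contains $j+1$ factors $P$, its columns are at Hilbert distance $O(e^{-cj})$ from each other, which gives the third. ∎

### Lifting to $d$ letters

The following device is the "simple extension" of [AV]. For $\sigma'$ in the Rauzy class of $\sigma$, form $\hat\sigma'$ by inserting $ab$ just before $\gamma$ in the top row and $ba$ at the front of the bottom row. Thus
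$$\hat\sigma=\begin{pmatrix}\cdots\ \alpha\ a\ b\ \gamma\ \cdots\\ b\ \ a\ \ \sigma_1\end{pmatrix}.$$
We reach $\hat\sigma$ from $\pi$ by letting $\alpha$ beat $b$ and then $a$.

An arrow $\sigma'\to\sigma''$ lifts to a path $\hat\sigma'\to\hat\sigma''$ as follows. Use the same winner and loser. If the loser is $\gamma$ and is moved in the top row, let the winner also beat $b$ and then $a$. This puts $ab$ back in front of $\gamma$.

The letters $a,b$ never win in a lifted path. Therefore the path from $\pi$ to $\hat\sigma$, followed by the lift of $A\in\mathcal A_n$, has matrix
$$\lambda\mapsto(Ax+wu,\ \lambda_a,\ \lambda_b),\qquad\text{where }Ae_\alpha\le u\le Ae_\gamma+e_\alpha .\tag{4}$$
Indeed, the first two arrows contribute $e_\alpha$ to $u$. Every column added later to columns $a$ and $b$ is also added to column $\gamma$, and the last such column is $Ae_\alpha$. In particular, all entries of $u$ are $\asymp R_n$.

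### The loops of stage $n$

Given positive integers $\ell,k$ and $A\in\mathcal A_n$, define a loop $S$ at $\hat\sigma$ in four steps.

| Step | Arrows | Ends at | The matrix sends $\lambda$ to |
|---|---|---|---|
| 1 | $\beta$ wins $\ell$ rounds; then $\alpha$ beats $\beta,\dots,\gamma$ | $\pi$ | $(V_\ell x,\ \lambda_a,\ \lambda_b)$ |
| 2 | $b$ beats the $m$ letters of $\sigma_1$ | $\pi'=\binom{\sigma_0\ a\ b}{b\ \sigma_1\ a}$ | $(x,\ \lambda_a,\ \lambda_b+\sum x_i)$ |
| 3 | $a$ beats $b$ exactly $k$ times; then $b$ beats $a$ | $\pi$ | $(x,\ \lambda_a+kw,\ w)$ |
| 4 | the path in (4) | $\hat\sigma$ | $(Ax+wu,\ \lambda_a,\ \lambda_b)$ |

The map $V_\ell$ first adds to $x_\alpha$ the coordinates that follow $\alpha$ in $\sigma_0$. It then adds to $x_\beta$ the sum of the coordinates that follow $\beta$ in $\sigma_1$, multiplied by $\ell$. So for $x\ge0$,
$$V_\ell x\ge x,\qquad \ell x_\alpha\le|V_\ell x|\le4\ell|x|.$$
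Multiplying the four matrices gives
$$S\lambda=\Big(V_\ell\,y,\ \ \lambda_a+kw,\ \ w+\sum y_i\Big),\qquad y=Ax+wu.\tag{5}$$

For a large integer $D$, put
$$\ell_n=D^{2n+2},\qquad K_n=D\ell_nR_n,\qquad Q_n=K_1\cdots K_n,\qquad Q_0=1 .$$
Let $\mathcal S_n$ be the set of loops $S$ with $\ell=\ell_n$, $K_n\le k<2K_n$ and $A\in\mathcal A_n$. It is prefix-free, because different values of $k$ diverge in Step 3 and different loops $A$ diverge in Step 4.

Let $S\in\mathcal S_n$, let $\lambda\ge0$ with $|\lambda|=1$, and write $S\lambda=(\tilde x,\tilde\lambda_a,\tilde\lambda_b)$. Every coordinate of $y$ in (5) is $\asymp R_n$. Hence there is $C_0\ge1$, independent of $D$, such that
$$\begin{gathered}\tilde x_i\ge R_n/C_0,\qquad \ell_nR_n/C_0\le|\tilde x|\le C_0\ell_nR_n,\\ K_nw\le\tilde\lambda_a\le2K_nw,\qquad R_n/C_0\le\tilde\lambda_b\le C_0R_n .\end{gathered}\tag{6}$$
Fix $D\ge3C_0$. Then $K_n=e^{O(n)}R_n\le e^{O(n^2)}$, and $|S\lambda|\asymp K_n|\lambda|$ for all $\lambda\ge0$.

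For $\omega=(S_1,S_2,\dots)\in\prod_n\mathcal S_n$, put $M_n=S_1\cdots S_n$ and $\Gamma_n(\omega)=M_n\mathbb R^d_+$. These are the *cones of level $n$*, and distinct ones have disjoint interiors. Let $E_n$ be their union and $N_n$ their number. We have
$$|M_n\lambda|=e^{O(n)}Q_n|\lambda|\quad(\lambda\ge0),\qquad \operatorname{vol}\{\lambda\in\Gamma_n(\omega):|\lambda|\le1\}=e^{O(n)}Q_n^{-d},\tag{7}$$
where the second estimate follows from the first as in (3). Since $\#\mathcal S_n=K_n\,\#\mathcal A_n$ and $m+1=d-1$, Lemma 1 gives
$$N_n\ge e^{-\eta n^3/3-O(n^2)}Q_n^{d-1}.\tag{8}$$

## 4. The cones shrink to two-dimensional sectors

Define two linear functionals by $s(\lambda)=2w-\sum x_i$ and $t(\lambda)=\sum x_i-w$.

**Lemma 2.** *For each $\omega$, the cone $\bigcap_n\Gamma_n(\omega)$ contains vectors $p=p(\omega)$ and $q=q(\omega)$ at which $(s,t)$ equals $(1,0)$ and $(0,1)$ respectively. They have norms $2$ and $3$, and depend continuously on $\omega$. There is a constant $C$ such that, with $\varepsilon_n=e^{-cn^3/3+Cn}$,*
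$$|\lambda-s(\lambda)p-t(\lambda)q|\le\varepsilon_n|\lambda|\qquad\text{for all }\lambda\in\Gamma_n(\omega).\tag{9}$$

*Proof.* For nonzero $\lambda\ge0$ put $\theta(\lambda)=w/|\lambda|$. Let $S\in\mathcal S_n$ and $|\lambda|=1$. By (6):

- If $\theta(\lambda)\ge\frac12$, then $\tilde\lambda_a\ge D\ell_nR_n/2\ge|\tilde x|$, so $\theta(S\lambda)\ge\frac12$.
- If $\theta(\lambda)\le1/\ell_n$, then $\tilde\lambda_a+\tilde\lambda_b\le3DR_n$, so $\theta(S\lambda)\le3C_0D/\ell_n\le1/\ell_{n-1}$.

Thus $\theta(M_ne_a)\ge\frac12$ and $\theta(M_ne_\alpha)\le1/\ell_0<\frac13$. By convexity, each $\Gamma_n(\omega)$ contains a vector with $(|x|,w)=(1,1)$ and a vector with $(|x|,w)=(2,1)$. By compactness, so does the intersection. Call these vectors $p$ and $q$.

In (5), replace $A$ by its rank-one approximation and delete the summand $\lambda_a$. The resulting map has rank at most two. It differs from $S$ by $O(\ell_ne^{-cn^2}R_n+1)=O(e^{-cn^2}K_n)$. Hence $\|\wedge^3S\|=O(e^{-cn^2}K_n^3)$, and so
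$$\|\wedge^3M_n\|\le e^{-cn^3/3+O(n)}Q_n^3 .$$
Apply this to $M_n^{-1}p\wedge M_n^{-1}q\wedge M_n^{-1}\lambda$ and use (7). We get
$$|p\wedge q\wedge\lambda|\le e^{-cn^3/3+O(n)}|\lambda|.$$
Since $(s\wedge t)(p\wedge q)=1$, we have $|p\wedge q|\gtrsim1$. So the same bound holds for the distance from $\lambda$ to the plane spanned by $p$ and $q$. The map $\lambda\mapsto s(\lambda)p+t(\lambda)q$ is a projection onto this plane with bounded norm, and (9) follows.

If $\omega'$ agrees with $\omega$ up to level $n$, then (9) gives $|p(\omega')-p(\omega)|\le2\varepsilon_n$ and $|q(\omega')-q(\omega)|\le3\varepsilon_n$. This proves continuity. ∎

## 5. An upper bound on every line

Fix a suspension vector $\tau$ for $\hat\sigma$ with $|\tau|=1$, and let $h=\Omega_{\hat\sigma}\tau>0$. Put $Z=\{\lambda\in\mathbb R^d:1\le|\lambda|\le30\}$.

**Lemma 3.** *If $I\subset Z$ is a segment of length $r$ parallel to $\tau$, then for all $n\ge1$,*
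$$\operatorname{length}(I\cap E_{n+2})\le e^{O(n^2)}\,\sqrt r\,/\,Q_n .$$

*Proof.* **(a) Separation.** Let $\lambda\in Z\cap E_{n+2}$, say $\lambda=M_nS_{n+1}S_{n+2}\lambda'$ with $\lambda'\geq0$. By the lower bound for $\tilde\lambda_b$ in (6), we have $\theta(S_{n+2}\lambda')\ge e^{-O(n)}$. Now apply (6) to $S_{n+1}$. It shows that every coordinate of $M_n^{-1}\lambda$ is at least
$$e^{-O(n)}|M_n^{-1}\lambda|\ge e^{-O(n)}/Q_n .$$
On the other hand, $|M_n^{-1}\tau|\le e^{O(n)}Q_n$ by (1) and (7). So there is a constant $C_1\geq1$ such that $\lambda+\xi\tau$ lies in the interior of $M_n\mathbb R^d_+$ whenever
$$|\xi|\le\delta_n:=C_1^{-n}Q_n^{-2}.$$
Consequently, points of $I\cap E_{n+2}$ in distinct cones of level $n$ are more than $\delta_n$ apart.

**(b) Confinement.** Fix a cone $M_{n-1}\mathbb R^d_+$ of level $n-1$. Its *children* are the cones $M_n\mathbb R^d_+$ with $M_n=M_{n-1}S$ and $S\in\mathcal S_n$. Their paths all begin with the same path $L$, namely $M_{n-1}$ followed by Steps 1 and 2. Define the linear functional $f(\lambda)=(L^{-1}\lambda)_b$.

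Suppose $\lambda\in Z$ lies in a child. The matrices of Steps 3 and 4 show that $f(\lambda)=w(M_n^{-1}\lambda)$. So by (7),
$$0\le f(\lambda)\le e^{O(n)}/Q_n .$$

The path $L$ ends at $\pi'=\binom{\sigma_0\ a\ b}{b\ \sigma_1\ a}$. Directly from the definition, $(\Omega_{\pi'}v)_a=-v_b$ for every $v$. Also $Le_a=M_{n-1}e_a$, because $a$ does not lose in Steps 1 and 2. Therefore (F3) gives
$$-f(\tau)=(\Omega_{\pi'}L^{-1}\tau)_a=(L^Th)_a=\langle h,M_{n-1}e_a\rangle\ge e^{-O(n)}Q_{n-1}.$$

Comparing the last two displays, all the children together meet $I$ inside a single interval of length
$$\frac{e^{O(n)}}{Q_nQ_{n-1}}=e^{O(n)}K_n\delta_n.\tag{10}$$

**(c) Counting.** If $r\le\delta_n$, then $r\le\sqrt r/Q_n$ and we are done. Otherwise let $j\in\{1,\dots,n\}$ be least with $r>\delta_j$.

Call a cone of level at most $n$ *active* if it meets $I\cap E_{n+2}$. At most one cone of level $j-1$ is active. This follows from (a) when $j>1$, and is trivial when $j=1$. By (a) and (b) at level $i\le n$, each cone of level $i-1$ has at most $e^{O(i)}K_i$ active children. Since $K_j\le e^{O(n^2)}$, the number of active cones of level $n$ is at most
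$$e^{O(n^2)}K_j\cdots K_n\le e^{O(n^2)}Q_n/Q_j .$$
By (10), each of them meets $I$ in length at most $e^{O(n^2)}Q_n^{-2}$. Finally, $r>\delta_j$ gives $1/Q_j\le e^{O(n)}\sqrt r$. Multiplying these bounds proves the lemma. ∎

Since $Q_{n+2}=e^{O(n^2)}Q_n$, we may shift the index by two. Fubini's theorem then gives, for $n\ge3$ and every ball $B\subset Z$ of radius $r$,
$$\operatorname{vol}(E_n\cap B)\le e^{O(n^2)}\,r^{d-1/2}/Q_n.\tag{11}$$

## 6. The dimension bound

Choose the loops $S_n\in\mathcal S_n$ independently and uniformly. Independently of them, choose $(s_0,t_0)$ uniformly in $[2,3]^2$. Let $\nu$ be the law of
$$s_0\,p(\omega)+t_0\,q(\omega).$$
This is a Borel probability measure supported in $\{10\le|\lambda|\le15\}$. We claim that, uniformly in $z$,
$$\nu(B(z,r))\le r^{\,d-\frac12-\frac\eta c-o(1)}\qquad\text{as }r\to0.\tag{12}$$

We may assume that $r$ is small and that $B(z,r)$ meets the support of $\nu$. Then $B(z,7r)\subset Z$. Let $n\ge3$ be least with $\varepsilon_n\le r$, so that
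$$\log(1/r)=cn^3/3+O(n^2).\tag{13}$$
Let $\mathcal G$ be the set of cones $\Gamma_n(\omega)$, taken over those $\omega$ for which $s_0p(\omega)+t_0q(\omega)\in B(z,r)$ for some $(s_0,t_0)\in[2,3]^2$.

The fixed linear map $(s,t)$ recovers $(s_0,t_0)$ from the random point, and it sends $B(z,r)$ to a set of area $O(r^2)$. By independence,
$$\nu(B(z,r))\le O(r^2)\,\#\mathcal G/N_n.\tag{14}$$

Next we show that each $\Gamma\in\mathcal G$ has substantial volume near $z$. Choose $\omega,s_0,t_0$ for $\Gamma$ as in the definition of $\mathcal G$. The map $(s,t)$ sends $\{\lambda\in\Gamma:|\lambda|\le1\}$ into $[-2,2]^2$. By (7) and the pigeonhole principle, this truncated cone has a subset $F$ with
$$\operatorname{vol}F\ge e^{-O(n)}r^2Q_n^{-d}$$
whose image lies in a square of side $r$. Let $(s_1,t_1)$ be a point of that image. By (9), $F\subset B(s_1p+t_1q,\,6r)$.

Since $s_0\ge s_1$ and $t_0\ge t_1$, the vector $(s_0-s_1)p+(t_0-t_1)q$ lies in the convex cone $\Gamma$. Translation by this vector therefore carries $F$ into $\Gamma\cap B(z,7r)$.

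The cones in $\mathcal G$ have disjoint interiors, so (11) yields
$$\#\mathcal G\cdot e^{-O(n)}r^2Q_n^{-d}\le\operatorname{vol}(E_n\cap B(z,7r))\le e^{O(n^2)}r^{d-1/2}/Q_n .$$
Together with (14) and (8), this gives
$$\nu(B(z,r))\le e^{O(n^2)}\,r^{d-1/2}\,\frac{Q_n^{d-1}}{N_n}\le e^{\eta n^3/3+O(n^2)}\,r^{d-1/2}.$$
By (13), this is (12).

By the mass distribution principle, every set of dimension less than $d-\frac12-\frac\eta c$ is $\nu$-null. Since $\eta<c/2$, this includes all hyperplanes. So almost surely the random point has rationally independent coordinates. It then lies in the interior of every $\Gamma_n(\omega)$, because the faces of these cones are rational. Its induction path is therefore $S_1S_2\cdots$.

The cones of this path all contain the independent vectors $p$ and $q$. By (F2), the exchange is minimal and not uniquely ergodic. Hence
$$\dim_H\mathcal N(\hat\sigma)\ge d-\tfrac12-\eta/c .$$
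Let $\eta\to0$. Since $\hat\sigma$ is in the Rauzy class of $\pi$, this proves the lower bound for every class containing a permutation of the form (2). With the quoted upper bound, the theorem of Chaika and Masur is proved. ∎

## 7. All permutations of genus at least two

We reduce the general case to (2) by a combinatorial argument similar to those in the appendix of [KZ]. We use three operations.

- Rauzy induction.
- Rauzy induction from the left, that is, its conjugate by the reversal of both rows.
- Merging two letters $i,j$ that occur as the consecutive pair $ij$ in both rows.

Each preserves the genus and the codimension of $\mathcal N$. For the first two, this follows from Section 2. For the third, the exchange depends on $\lambda_i,\lambda_j$ only through their sum, and $i,j$ have identical rows and columns in $\Omega$.

Let $\pi$ be irreducible of genus at least two, and let $b$ be its first bottom letter. Under Rauzy induction, $b$ stays first in the bottom row. It must lose at some point of a positive loop, so we can reach a permutation
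$$\begin{pmatrix}U_0\ \ b\\ b\ \ U_1\end{pmatrix}.$$
Every permutation of this shape is irreducible. Letting $b$ win on the right rotates $U_1$, and letting it win on the left rotates $U_0$. We may therefore regard $U_0$ and $U_1$ as cyclic words. After merging letters, we may assume that no consecutive pair $ij$ occurs in both. We again write $d$ for the number of letters. The genus is unchanged, so $d\ge4$.

For any letter $a\ne b$, write the cyclic words as $U_0=a\sigma_0$ and $U_1=a\sigma_1$. Rotating them gives the shape (2). It remains to choose $a$ so that $\sigma$ is irreducible.

Call a set of letters a *block* if its size is between $2$ and $d-2$ and it is an arc of both cyclic words. If $\sigma$ is reducible, some nonempty proper set $J$ of its letters is an initial segment of both $\sigma_0$ and $\sigma_1$. Then $J\cup\{a\}$ is a block. So if there are no blocks, any $a$ works.

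Otherwise let $H$ be a smallest block, and let $a$ be its first letter in $U_0$. Suppose $a$ were also its first letter in $U_1$. Then $H\setminus\{a\}$ would be an arc of both words, and hence a single letter by minimality. This would give a common consecutive pair, which we have excluded. So $H$ contains the predecessor of $a$ in $U_1$, which is the last letter of $\sigma_1$.

Now suppose a set $J$ as above existed. The block $J\cup\{a\}$ starts at $a$ in $U_0$ and is at least as large as $H$, so it contains $H$. Then the proper initial segment $J$ contains the last letter of $\sigma_1$, which is impossible. Thus $\sigma$ is irreducible, and the Theorem follows from Section 6. ∎

## 8. Translation surfaces

The slicing argument of [AC] now applies to every stratum.

**Corollary.** *In every connected component of every stratum of genus at least two, almost every translation surface has a set of non-uniquely ergodic directions of Hausdorff dimension $\frac12$.*

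*Proof.* This dimension is at most $\frac12$ [Ma], and it is almost everywhere constant on the component [MS; see also AC].

For a suitable $\pi$ of the same genus, pairs $(\lambda,\tau)$ of a length vector and a suspension vector are local coordinates on an open subset of the component. The vertical flow of the surface $X(\lambda,\tau)$ has the exchange $(\pi,\lambda)$ as a return map [V2]. The surface $X(\lambda+\xi\tau,\tau)$ is a shear of $X(\lambda,\tau)$ [MW]. So the non-uniquely ergodic directions of $X(\lambda,\tau)$ have dimension at least that of $\mathcal N(\pi)\cap(\lambda+\mathbb R\tau)$.

Let $0<\rho<\frac12$. The Marstrand–Mattila slicing theorem [Mat, Chapter 10] says the following. If a Borel subset of $\mathbb R^d$ has dimension greater than $d-1+\rho$, then in almost every direction a positive-measure set of lines meets it in dimension at least $\rho$.

Apply this to the rationally independent points of $\mathcal N(\pi)$. They form a Borel set by (F2), and it has dimension $d-\frac12$ by the Theorem. Suspension vectors form an open set, so by Fubini the almost-everywhere constant is at least $\rho$. Let $\rho\to\frac12$. ∎

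## References

[AC] J. Athreya, J. Chaika, *The Hausdorff dimension of non-uniquely ergodic directions in $\mathcal H(2)$ is almost everywhere $1/2$*, Geom. Topol. 19 (2015); arXiv:1404.4657.

[AV] A. Avila, M. Viana, *Simplicity of Lyapunov spectra: proof of the Zorich–Kontsevich conjecture*, Acta Math. 198 (2007).

[Bi] G. Birkhoff, *Extensions of Jentzsch's theorem*, Trans. Amer. Math. Soc. 85 (1957).

[CM] J. Chaika, H. Masur, *The set of non-uniquely ergodic $d$-IETs has Hausdorff codimension $1/2$*, Invent. Math. 222 (2020); arXiv:1801.00770.

[K1] M. Keane, *Interval exchange transformations*, Math. Z. 141 (1975).

[K2] M. Keane, *Non-ergodic interval exchange transformations*, Israel J. Math. 26 (1977).

[Ke] S. Kerckhoff, *Simplicial systems for interval exchange maps and measured foliations*, Ergodic Theory Dynam. Systems 5 (1985).

[KZ] M. Kontsevich, A. Zorich, *Connected components of the moduli spaces of Abelian differentials with prescribed singularities*, Invent. Math. 153 (2003).

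[Ma] H. Masur, *Hausdorff dimension of the set of nonergodic foliations of a quadratic differential*, Duke Math. J. 66 (1992).

[Mat] P. Mattila, *Geometry of Sets and Measures in Euclidean Spaces*, Cambridge University Press, 1995.

[MS] H. Masur, J. Smillie, *Hausdorff dimension of sets of nonergodic measured foliations*, Ann. of Math. 134 (1991).

[MW] Y. Minsky, B. Weiss, *Cohomology classes represented by measured foliations, and Mahler's question for interval exchanges*, Ann. Sci. Éc. Norm. Supér. 47 (2014).

[V1] W. Veech, *Interval exchange transformations*, J. Analyse Math. 33 (1978).

[V2] W. Veech, *Gauss measures for transformations on the space of interval exchange maps*, Ann. of Math. 115 (1982).

[Vi] M. Viana, *Ergodic theory of interval exchange maps*, Rev. Mat. Complut. 19 (2006).

[W1] Y. Wei, *Hausdorff dimension of nonergodic directions in higher genus via effective equidistribution*, arXiv:2611.07833.

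[W2] Y. Wei, *Nonergodic directions and arbitrarily slow divergence for typical surfaces in $\mathcal H_1(1,1)$*, arXiv:2612.03787.
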